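\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\co}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\p}{\mathfrak p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\ord}{ord}

\title[Explicit bounds for $S$-unit equations]{Explicit bounds for $S$-unit equations with subpolynomial dependence on the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the solutions of $S$-unit equations, explicitly in all parameters including the number field. Compared with Gy\H ory's bound, the nearly linear dependence on a prime norm becomes subpolynomial and the factor exponential in $|S|$ disappears. The bound comes from an estimate at a single place, which also gives $\ord_p(a^{p-1}-b^{p-1})\le 4p^{7/10}\log a$ for all large primes $p$.
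\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $S$ a finite set of places containing the infinite ones, and $\alpha,\beta\in K^*$. Many effective Diophantine results rest on height bounds for the equation
\begin{equation}\label{eq:unit}
\alpha x+\beta y=1\quad\text{in } x,y\in\co_S^*.
\end{equation}
The best explicit bounds known to us for general $K$ are those of Gy\H ory and Yu \cite{GY}, Le Fourn \cite{LF} and Gy\H ory \cite{Gy}; see also \cite{GL}. They use $p$-adic logarithmic forms, and therefore contain, almost to the first power, the norm of a prime in $S$.

Over $\Q$ there has been rapid progress. For coprime positive integers $a+b=c$ with $R=\operatorname{rad}(abc)$, Stewart and Yu \cite{SY} proved $\log c\le R^{1/3+o(1)}$. Zhang \cite{Zh} has proposed a proof of $\log c\le R^{o(1)}$, and Pasten \cite{P3} has obtained $\log c\le R^{O(1/\log\log R)}$. Moreover, the preprint \cite{H10} invokes a proof by OpenAI of the $abc$ conjecture over a fixed number field, and \cite[Theorem 3.1]{Ten} quotes an effective version over $\Q$. We know these last two results only from those quotations, and we do not use them.

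Theorem \ref{thm:1} below improves Gy\H ory's bound over every number field. It falls short of the $abc$ conjecture, which gives a far smaller bound when $K$ is fixed and $S$ grows. Our results go beyond the quoted forms of that conjecture in two respects. First, Theorem \ref{thm:1} is numerically explicit and uniform in $K$. Second, it is deduced from a bound at one place, Theorem \ref{thm:3}, which saves a power of the height, where the conjecture saves an arbitrary constant factor. This gives a power saving for Fermat quotients at every large prime (Corollary \ref{cor:4}).

\section{Bounds for the solutions of $S$-unit equations}

Let $d$ be the degree of $K$ and $D_K$ the absolute value of its discriminant. Put $d_w=1$, $2$ or $0$ according as the place $w$ is real, complex or finite. At an infinite place, $|\cdot|_w$ is the $d_w$-th power of the ordinary absolute value, and $|\gamma|_\p=N(\p)^{-\ord_\p\gamma}$. The product formula holds, and the height is $h(\gamma)=d^{-1}\sum_w\log^+|\gamma|_w$. We write $\log^*u=\max(1,\log u)$.

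Let $s=|S|$, let $t$ be the number of prime ideals in $S$, and let $R_S$ be the $S$-regulator. Let $P_S$ and $P'_S$ be the largest and the third largest of the norms of these primes, with the value $1$ if there are too few primes. Put $H=\max(h(\alpha),h(\beta),1)$.

\begin{thmA}[Gy\H ory {\cite[Theorem 1]{Gy}}]
If $t>0$, the solutions of \eqref{eq:unit} have height less than
\[
s^5(16e)^{3r+4t+7}d^{4r+2t+7}\,\mathcal R^{t+4}\,
\frac{P'_S}{\log^*P'_S}\Bigl(1+\frac{\log^*\log P_S}{\log^*P'_S}\Bigr)R_SH.
\]
Here $r$ is the unit rank, and $\mathcal R$ is the maximum of the class number and an explicit multiple of the regulator of $K$.
\end{thmA}

For a finite set $T$ of places put
\[
\Omega_T=\prod_{\p\in T}\frac{\log N(\p)}{1-N(\p)^{-1}},
\]
the product being over the prime ideals in $T$. For $P\ge1$ put
\begin{equation}\label{eq:L}
\begin{gathered}
L=L(P)=2\log(PD_K)+8t+4d\log(ds)+44d,\\
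\Psi(P)=\exp\bigl(5\sqrt{dL\log L}\bigr).
\end{gathered}
\end{equation}

\begin{thm}\label{thm:1}
For all $x,y$ satisfying \eqref{eq:unit} we have
\[
\max(h(x),h(y))\le D_K^{1/2}\,
\min\bigl\{\Omega_S\,\Psi(P'_S),\ \Omega_S^{2/3}\,\Psi(P_S)\bigr\}\,H.
\]
\end{thm}

For the comparison with Theorem A, recall that $\prod_{\p\in S}\log N(\p)\le5R_S$; see \cite[(5.11)]{Gy}. At most $d$ primes have a given norm, so $\Omega_S\le5(t+1)^dR_S$. For fixed $K$, the first bound of Theorem \ref{thm:1} is therefore at most
\[
\exp\Bigl(c\sqrt{s\log^*s}+c\sqrt{\log^*P'_S\,\log^*\log^*P'_S}\Bigr)R_SH,\qquad c=c(K).
\]
Thus $P'_S/\log^*P'_S$ is replaced by $(P'_S)^{o(1)}$, the factor exponential in $t$ becomes $e^{o(t)}$, and the factor involving $P_S$ is removed.

The second bound lowers the exponent of $R_S$. Every factor of $\Omega_S$ exceeds $e^{1/4}$, so $t\le4\log\Omega_S$. Hence, for each $\varepsilon>0$,
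\[
\max(h(x),h(y))\le c(d,\varepsilon)\,D_K^{1/2+\varepsilon}P_S^{\varepsilon}\,\Omega_S^{2/3+\varepsilon}H
\]
with an effective constant, and the same holds with $R_S$ in place of $\Omega_S$. When $s$ and $P'_S$ are both small, the earlier bounds can still be the smaller ones.

Over $\Q$, Theorem \ref{thm:1} can be combined with Pasten's theorem on products of valuations \cite{P1}.

\begin{cor}\label{cor:2}
There is an absolute constant $C$ such that all coprime positive integers $a+b=c$, with $R=\operatorname{rad}(abc)$, satisfy
\[
\log c\le\exp\bigl(C\sqrt{\log R\,\log^*\log R}\bigr).
\]
\end{cor}

This improves \cite[Theorem 1.1]{P3} and removes the extra factors from the $abc$ bounds of \cite{P2}. It is weaker than the $abc$ conjecture, and we record it because its proof is independent of the announced one.

\section{Bounds at a single place}

The next theorem takes over the role played in \cite{Gy} by logarithmic forms.

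\begin{thm}\label{thm:3}
Let $\xi\in K\setminus\{0,1\}$, let $T$ be a finite set of prime ideals, and let $G\ge1$ satisfy
\[
\sum_{\p\notin T}|\ord_\p\xi|\log N(\p)\le G.
\]
Let $v$ be a place of $K$, let $k\ge2$ be an integer, and put $\kappa=d\log(ek)$. Suppose that
\begin{equation}\label{eq:Lam}
\Lambda\ge2\kappa+4|T|+\log D_K+14,
\end{equation}
and, if $v$ is a prime ideal, that $\Lambda$ is an integer multiple of $\log N(v)$. Then
\[
-\log|\xi-1|_v\le4\Lambda\max\Bigl\{\frac{d\,h(\xi)}k,\
D_K^{1/2}\,\Omega_T\,G\exp\Bigl(\sqrt{\kappa\Lambda}+\frac\kappa2+11\Bigr)\Bigr\}.
\]
\end{thm}

\begin{cor}\label{cor:4}
Let $a>b\ge1$ be coprime integers. For all primes $p$ beyond an effective bound depending on $a$ and $b$,
\[
\ord_p(a^{p-1}-b^{p-1})\le4p^{7/10}\log a.
\]
\end{cor}

Stewart \cite{St} proved the bound $p\exp(-\log p/(52\log\log p))\log a$, and Jaswal \cite{Ja} obtained a power saving on average over $p$. A direct application of the $abc$ conjecture gives only $o(p/\log p)$. The sharper inequality claimed in \cite{IUT}, which depends on inter-universal Teichm\"uller theory, would give the exponent $2/3$.

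The proof of Theorem \ref{thm:3} has two parts. A box principle finds many elements of $K$ which are close to each other at $v$, and which have small height after twisting by different fractional powers of $\xi$. Over $\Q$ this idea appears in Pasten \cite[\S5.2]{P3}, who builds on Zhang \cite{Zh}. The use of high order roots in effective approximation goes back to Bombieri \cite{Bo}.

An interpolation determinant with two families of rows, as in \cite[Lemma 3.1]{P3}, then shows that such elements cannot exist. In \cite{P3} the error term is exponential in the number $k$ of elements. The main new point here is that it can be made logarithmic in $k$. For this we treat the points $1$ and $\xi$ symmetrically, and take the zero estimate from the semistability of a vector bundle. The construction was suggested by Bogomolov's restriction argument and by the use of semistability in Faltings and W\"ustholz \cite{FW}.

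\section{Auxiliary results}

Throughout this section we fix integers
\[
k\ge2,\qquad q\ge16k^2,\qquad 0\le n_1<\dots<n_k<q,
\]
and a rational number $\theta\in(0,1]$. We put
\[
\nu_i=\frac{n_i}q,\qquad \tau=\frac kq,\qquad
\tau_1=\frac{\tau}{1+\theta},\qquad \tau_2=\theta\tau_1,
\]
so that $\tau_1+\tau_2=\tau$. Let $V$ be the space of linear forms in $U_1,\dots,U_k$, and let
\[
F=U_1+\dots+U_k,\qquad A=X_1U_1+\dots+X_kU_k.
\]
The letters $m,m'$ denote vectors in $\Z_{\ge0}^k$ with coordinate sum $N$.

\begin{lemma}\label{lem:1}
Give $X_1,\dots,X_k$ non-zero complex values, and let $\xi\in\C\setminus\{0,1\}$. Let $f=\sum_mf_m(z)U^m$, where the $f_m\in\C(z)$ have no poles outside $\{0,1,\xi,\infty\}$. Assume that
\begin{enumerate}
\item[(a)] $\ord_0f_m>-\nu\cdot m$ and $\ord_\infty f_m\ge\nu\cdot m+N/q$ for all $m$;
\item[(b)] for $j\ge1$, the coefficient of $(z-1)^{-j}$ in the expansion of $f$ at $1$ is divisible by $F^{\lceil j/\tau_1\rceil}$, and that of $(z-\xi)^{-j}$ at $\xi$ is divisible by $A^{\lceil j/\tau_2\rceil}$.
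\end{enumerate}
Then $f=0$.
\end{lemma}

\begin{proof}
Let $Q$ be a common denominator of $1/q,\tau_1,\tau_2$. Let $\pi:C\to\mathbb P^1$ be the Galois cover obtained by adjoining $Q$-th roots of $z$, $z-1$ and $z-\xi$. Define a vector bundle $\cE\subset V\otimes\C(C)$ by the following local bases:
\[
\begin{array}{ll}
z^{-\nu_i}U_i\quad(1\le i\le k)&\text{above }0,\\
z^{-\nu_i-1/q}U_i\quad(1\le i\le k)&\text{above }\infty,\\
(z-1)^{-\tau_1}F,\ U_2,\dots,U_k&\text{above }1,\\
(z-\xi)^{-\tau_2}A,\ U_2,\dots,U_k&\text{above }\xi,\\
U_1,\dots,U_k&\text{elsewhere}.
\end{array}
\]
It is Galois stable, and $\deg\cE/\deg\pi=-k/q+\tau_1+\tau_2=0$. Let $\cE_0\subset\cE$ be defined in the same way, but with the basis $U_1,\dots,U_k$ above $1$ and $\xi$.

We claim that $\cE$ is semistable. Otherwise its maximal destabilizing subbundle $\cG$ has positive degree. Being unique, $\cG$ is Galois stable, so its generic fibre is defined over $\C(z)$. Let $b$ be its rank, and put $\cG_0=\cG\cap\cE_0$.

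Put $y=z^{1/q}$, and let $V'$ be the $\C$-span of the vectors $y^{-n_i}U_i$. Then $\cE_0$ is the pull-back of $V'\otimes\co(-1)$ from the $y$-line. On this line the generic fibre of $\cG$ defines a subbundle $\cG'\subset V'\otimes\co$, of degree $-\delta$ say, and
\[
\deg\cG_0/\deg\pi=-(\delta+b)/q.
\]
By Grothendieck's splitting theorem, $\cG'$ is generically spanned by $b$ polynomial vectors whose degrees add up to $\delta$. So the smallest subspace $V''\subset V'$ with $\cG'\subset V''\otimes\co$ has dimension at most $\delta+b$. This subspace is stable under $y\mapsto e^{2\pi i/q}y$, which acts on $V'$ with distinct eigenvalues. Hence $V''$ is spanned by some of the $y^{-n_i}U_i$.

If $V''=V'$, then $\delta+b\ge k$. Since $\cG/\cG_0$ embeds in $\cE/\cE_0$, we get $\deg\cG/\deg\pi\le-k/q+\tau_1+\tau_2=0$. If $V''\ne V'$, one coordinate vanishes identically on $\cG$. All coefficients of $F$ and $A$ are non-zero, so a local section of $\cE$ with a vanishing coordinate belongs to $\cE_0$. Then $\cG=\cG_0$ has negative degree. Both cases are impossible, and the claim follows.

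In characteristic zero, symmetric powers of a semistable bundle on a smooth projective curve are semistable \cite[Corollary 6.4.14]{La}. Thus $\operatorname{Sym}^N\cE$ is semistable of degree $0$. By (a) and (b), $f$ is a global section of it which vanishes above $0$. If $f\ne0$, it generates a line subbundle of positive degree, a contradiction.
\end{proof}

The length $\ell(P)$ of a polynomial is the sum of the absolute values of its coefficients.

\begin{prop}\label{prop:2}
Let $a\in(\C^*)^k$ and $\xi\in\C\setminus\{0,1\}$. There is a sequence of polynomials $P\in\Z[X_1,\dots,X_k,Z]$, homogeneous in $X$ of degree $D\to\infty$, with the following properties.
\begin{enumerate}
\item[(i)] $P(a,\xi)\ne0$.
\item[(ii)] Every monomial $X^\mu Z^l$ of $P$ has $0\le l-\nu\cdot\mu\le D/q+o(D)$.
\item[(iii)] Every monomial $X_1^{D-|\omega|}Y^\omega T^j$ of $P(X_1,X_1+Y_2,\dots,X_1+Y_k,1+T)$ has
$|\omega|+j/\tau_1\ge(1-\theta/2)D-o(D)$.
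\item[(iv)] $\log\ell(P)\le\frac12(1+1/\theta)D\log(ek)+o(D)$.
\end{enumerate}
\end{prop}

\begin{proof}
We let $N\to\infty$ with all other data fixed. Let $\rho=\binom{N+k-1}{k-1}$ be the number of vectors $m$, and put $\sigma=\binom{N+k-1}{k+1}$. We write $\approx$, $\lesssim$, $\gtrsim$ for relations valid up to an additive error $o(\sigma)$. We have $\rho N\log N=o(\sigma)$ and
\[
\sum_mm_1=\frac{\rho N}k,\quad \sum_mm_1m_2=\sigma,\quad
\sum_mm_1^2\approx2\sigma,\quad \rho N^2\approx k(k+1)\sigma.
\]

\emph{Step 1: the determinant.} Consider the functions of the first and second kind
\begin{equation}\label{eq:rows}
\frac{F^bU^\omega}{(z-1)^{j}}\quad(b=\lceil j/\tau_1\rceil),\qquad
\frac{A^bU^\omega}{(z-Z)^{j}}\quad(b=\lceil j/\tau_2\rceil),
\end{equation}
where $j\ge1$, $\omega\in\Z_{\ge0}^k$ and $|\omega|=N-b$. Label such a function by $(m,j)$, with $m=\omega+(b,0,\dots,0)$. The labels of kind $i$ are the pairs with $1\le j\le\tau_im_1$. Their number is $R_i=\tau_i\rho N/k+O(\rho)$, and summation over them gives
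\begin{equation}\label{eq:sums}
\sum j\approx\tau_i^2\sigma,\qquad \sum b\approx\tau_i\sigma,\qquad \sum m_1\approx2\tau_i\sigma.
\end{equation}

Form a matrix with one row for each function \eqref{eq:rows}, and one column for each pair $(m,l)$ with $l\in\Z$ and
\[
\nu\cdot m\le l\le\nu\cdot m+N/q.
\]
The entry is the coefficient of $U^mz^{-l-1}$ in the expansion at $z=\infty$. It lies in $\Z[X,Z]$, because
\[
(z-Z)^{-j}=\sum_{l\ge j-1}\binom l{j-1}Z^{l-j+1}z^{-l-1}.
\]
All columns have $0\le l\le N$, and their number is $R_1+R_2+O(\rho)$.

At $(X,Z)=(a,\xi)$ the rows are independent. Indeed, the functions \eqref{eq:rows} are independent, so a relation between the rows gives a linear combination of them which has a pole at $1$ or $\xi$ and has zero coefficient at every column. Subtract from it the terms $U^mz^{-l-1}$ of its expansion with $0\le l<\nu\cdot m$, and multiply by $z$. The result is non-zero and satisfies (a) and (b), contrary to Lemma \ref{lem:1}.

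Choose a maximal minor $\Delta(X,Z)$ with $\Delta(a,\xi)\ne0$. It omits $O(\rho)$ columns. By \eqref{eq:sums}, it is homogeneous in $X$ of degree $D\approx\tau_2\sigma$.

Two remarks will be used repeatedly. First, suppose that in the rows of one kind the $U^\omega$ are replaced by the monomials in another basis of $V$. Then $\Delta$ is multiplied by a power of the determinant of that basis.

Second, suppose that to each $m$ we attach $c_m$ non-negative reals at mutual distances at least $1$, where $\sum c_m=R_2$. By the Cauchy--Schwarz inequality, the sum of all these reals is at least
\begin{equation}\label{eq:CS}
\sum_m\binom{c_m}2\ge\frac{R_2^2}{2\rho}-\frac{R_2}2\gtrsim\frac12\tau_2^2\sigma.
\end{equation}

\emph{Step 2: a factor of $\Delta$.} Over $\Q(X)$ choose a basis $W_1=F$, $W_2=A$, $W_3,\dots,W_k$ of $V$. Up to a factor independent of $Z$, we may compute $\Delta$ from the rows
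\[
W^m(z-1)^{-j}\quad(j\le I_m),\qquad W^m(z-Z)^{-j}\quad(j\le J_m),
\]
where $I_m=\lfloor\tau_1m_1\rfloor$ and $J_m=\lfloor\tau_2m_2\rfloor$. For each $m$, express these functions in terms of
\[
W^mz^i(z-1)^{-I_m}(z-Z)^{-J_m}\qquad(0\le i<I_m+J_m),
\]
whose expansions at $\infty$ have coefficients polynomial in $Z$. Up to sign, the transition determinant is the resultant $(Z-1)^{I_mJ_m}$. Therefore $(Z-1)^g$ divides $\Delta$ in $\Z[X,Z]$, where
\[
g=\sum_mI_mJ_m\approx\tau_1\tau_2\sigma.
\]

\emph{Step 3: the monomials of $\Delta$.} Each non-zero term in the expansion of $\Delta$ is a multiple of a single monomial $X^\mu Z^{l'}$. Here $l'-\nu\cdot\mu$ equals a constant independent of the term, plus
\[
\Sigma=\sum(l-\nu\cdot m),
\]
the sum being over the columns assigned to rows of the second kind. Applying \eqref{eq:CS} to the numbers $l-\nu\cdot m$, and then to the numbers $N/q-(l-\nu\cdot m)$, we find
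\[
\tfrac12\tau_2^2\sigma\lesssim\Sigma\lesssim R_2N/q-\tfrac12\tau_2^2\sigma.
\]
As $R_2N/q\approx\tau_2(\tau+1/q)\sigma$, the numbers $l'-\nu\cdot\mu$ lie in an interval of length $\lesssim g+D/q$. Let $l_0$ be the integer part of the least of them, and put
\[
P=Z^{-l_0}(Z-1)^{-g}\Delta.
\]
In the coefficient of $X^\mu$, division by $(Z-1)^g$ keeps the lowest exponent of $Z$ and reduces the highest by $g$. This proves (i) and (ii).

\emph{Step 4: proof of} (iii). By homogeneity we may put $X_1=1$, $X_i=1+Y_i$ for $i\ge2$, and $Z=1+T$. Give $Y_i$ the weight $\tau_1$ and $T$ the weight $1$. Put
\[
u_{m,j}=F^{m_1}U_2^{m_2}\cdots U_k^{m_k}(z-1)^{-j}.
\]
The bases $F,U_2,\dots,U_k$ and $A,U_2,\dots,U_k$ have determinant $1$. So we may take as rows the $u_{m,j}$ with $j\le\tau_1m_1$, and the functions
\[
A^{m_1}U_2^{m_2}\cdots U_k^{m_k}(z-Z)^{-j}\qquad(j\le\tau_2m_1).
\]

Expand the latter using $A=F+\sum_{i\ge2}Y_iU_i$ and $z-Z=(z-1)-T$. The coefficient of $u_{m',j'}$ is homogeneous of weight
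\[
(\tau_1m_1-j)+(j'-\tau_1m'_1),
\]
and only $j'\le N+1$ contributes to the matrix. Now expand $\Delta$ multilinearly. In a non-zero term the $R_2$ pairs $(m',j')$ are distinct. They also satisfy $j'>\tau_1m'_1$, since otherwise a row of the first kind is repeated. By \eqref{eq:sums} and \eqref{eq:CS}, the weight of the term is
\[
\gtrsim(2\tau_1\tau_2-\tau_2^2)\sigma+\tfrac12\tau_2^2\sigma.
\]
Division by $T^g(1+T)^{l_0}$ leaves a lowest weight $\gtrsim\tau_1\tau_2\sigma-\frac12\tau_2^2\sigma\approx\tau_1(1-\theta/2)D$. This is (iii).

\emph{Step 5: proof of} (iv). Let $|X_i|=|Z|=1$. In the rows of the two kinds, pass to orthonormal bases of $V$ beginning with $F/\sqrt k$ and $A/\sqrt k$ respectively. This does not change $|\Delta|$. The numerator of the row $(m,j)$ becomes $k^{b/2}$ times the image of $U^m$ under a unitary substitution.

The monomials $U^m/\sqrt{m!}$, where $m!=\prod m_i!$, are orthonormal for a unitarily invariant inner product. Hence the entry of this row in the column $(m',l)$ has modulus at most
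\[
k^{b/2}\sqrt{m!/m'!}\,\binom l{j-1}\le k^{b/2}\sqrt{m!/m'!}\;q^je^{N/q}.
\]

The factorials cancel to leading order. To see this, put $\gamma_m=\log(N!/m!)$, which lies in $[0,N\log k]$ and is symmetric in the coordinates of $m$. Its sum over the rows is $\approx\tau\sum_mm_1\gamma_m=(N/q)\sum_m\gamma_m$. Its sum over the columns of $\Delta$ is also $\approx(N/q)\sum_m\gamma_m$.

Since $\log(R_1+R_2)!=o(\sigma)$ and $(R_1+R_2)N/q\lesssim\frac32\tau^2\sigma$, it follows from \eqref{eq:sums} that
\[
\log\max|\Delta|\lesssim\tfrac12\tau\sigma\log k+\tau^2\sigma\bigl(\log q+\tfrac32\bigr).
\]

The coefficient of $X^\mu$ in $P$ has the same Mahler measure as the coefficient of $X^\mu$ in $\Delta$, and this is at most $\max|\Delta|$. By (ii), its length is therefore at most $2^{D/q+o(D)}\max|\Delta|$. There are at most $(D+1)^k$ exponents $\mu$, and $D/q\lesssim\frac12\tau^2\sigma$. Finally $\tau(\log q+2)\le2k/\sqrt q\le\frac12$. Altogether
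\[
\log\ell(P)\lesssim\tfrac12\tau\sigma\log(ek),
\]
which is (iv), because $\tau\sigma\approx(1+1/\theta)D$.
\end{proof}

\begin{prop}\label{prop:3}
Let $\xi\in K\setminus\{0,1\}$, $a_1,\dots,a_k\in K^*$ and $\Lambda\ge\kappa=d\log(ek)$. Let $M_w$ be positive reals, almost all equal to $1$, such that
\[
|a_i|_w|\xi|_w^{\nu_i}\le M_w\quad\text{for all $i$ and all places $w$.}
\]
Suppose that at some place $v$
\[
|a_i-a_1|_v\le M_ve^{-\Lambda}\quad(1\le i\le k),\qquad |\xi-1|_v\le e^{-2q\Lambda/k}.
\]
Then
\[
\Lambda\le\sum_w\log M_w+\frac{d\,h(\xi)}q+\sqrt{\kappa\Lambda}+\frac\kappa2+5.
\]
\end{prop}

\begin{proof}
Embed $K$ in $\C$ and take $P$ from Proposition \ref{prop:2}. By (ii), at every place
\[
|P(a,\xi)|_w\le\ell(P)^{d_w}M_w^D\max(1,|\xi|_w)^{D/q+o(D)}.
\]
At $v$ we use instead the polynomial in (iii), whose length is at most $4^{D+o(D)}\ell(P)$. We have $|\xi|_v\ge2^{-d_v}$, and so $|a_1|_v\le2^{d_v}M_v$. Also $2q/k\ge1/\tau_1$. Hence
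\[
|P(a,\xi)|_v\le\bigl(8^D\ell(P)\bigr)^{d_v}M_v^D\,e^{-(1-\theta/2)\Lambda D+o(D)}.
\]
Apply the product formula to $P(a,\xi)\ne0$, use (iv), and let $D\to\infty$. This gives
\[
\Bigl(1-\frac\theta2\Bigr)\Lambda\le\sum_w\log M_w+\frac{d\,h(\xi)}q
+\frac\kappa2\Bigl(1+\frac1\theta\Bigr)+\log64.
\]
The hypotheses do not involve $\theta$, so we may let $\theta$ tend to $\sqrt{\kappa/\Lambda}$.
\end{proof}

\begin{lemma}\label{lem:4}
Let $b_w>0$ be given for all places $w$, with $b_\p\in N(\p)^{\Z}$ and $b_w=1$ for almost all $w$. If $y=D_K^{-1/2}\prod_wb_w\ge1$, then at least $y$ elements $a\in K^*$ satisfy $|a|_w\le b_w$ for all $w$.
\end{lemma}

\begin{proof}
The finite conditions define a lattice in $K\otimes\mathbb R$. The infinite conditions define a compact symmetric convex body, whose volume is at least $2^dy$ times the covolume of the lattice. By van der Corput's form of Minkowski's theorem \cite[Chapter III, Theorem II]{Ca}, the body contains at least $2\lfloor y\rfloor\ge y$ non-zero lattice points.
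\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Put $\lambda=-\log|\xi-1|_v$, and assume that the asserted bound fails. Then $2^{-d_v}\le|\xi|_v\le2^{d_v}$. In particular, if $v\in T$ we may delete it from $T$, so we assume $v\notin T$. Put
\[
E=\sqrt{\kappa\Lambda}+\frac\kappa2+6,\qquad X=e^{\Lambda-E},\qquad
q=\Bigl\lfloor\frac{k\lambda}{2\Lambda}\Bigr\rfloor.
\]
Our assumption gives
\begin{equation}\label{eq:q}
q>d\,h(\xi),\qquad q\ge200\,k\,e^ED_K^{1/2}\Omega_TG.
\end{equation}
Since $E>\kappa$, we also have $q\ge16k^2$. From $\sqrt{\kappa\Lambda}\le(\kappa+\Lambda)/2$ and \eqref{eq:Lam} we get
\begin{equation}\label{eq:X}
X\ge e^{2|T|+1}D_K^{1/2}.
\end{equation}

We first choose the numbers $M_w$. For $u\in\mathbb R^T$ put $\varphi(u)=\sum_{\p\in T}\{u_\p\}\log N(\p)$, where the braces denote fractional parts. Integration over $[0,1)^T$ gives
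\[
\int e^{-\varphi}=\frac1{\Omega_T},\qquad \int\varphi e^{-\varphi}\le\frac{|T|}{\Omega_T},
\qquad\text{whence}\qquad \int_{\varphi\le2|T|}e^{-\varphi}\ge\frac1{2\Omega_T}.
\]
For the integers $0\le n<q/G$, put $\varphi_n=\varphi\bigl((u_\p+\frac nq\ord_\p\xi)_{\p\in T}\bigr)$. By averaging, we can fix $u$ so that
\begin{equation}\label{eq:avg}
\sum_{n:\ \varphi_n\le2|T|}e^{-\varphi_n}\ge\frac q{2G\Omega_T}.
\end{equation}
Let $M_\p=N(\p)^{u_\p}$ for $\p\in T$, and $M_\p=\max(1,|\xi|_\p)^{1/G}$ for the other primes. Choose the $M_w$ at the infinite places so that $\prod_wM_w=X$.

Next we count the pairs $(n,a)$ with $0\le n<q/G$, $a\in K^*$ and
\begin{equation}\label{eq:box}
|a|_w\le M_w|\xi|_w^{-n/q}\quad\text{for all }w.
\end{equation}
The right-hand sides have product $X$. Round them down to powers of $N(\p)$ at the primes of $T$, which costs the factor $e^{-\varphi_n}$. At the other primes they are at least $1$, and their product is at most $e$ by the hypothesis on $G$; replace them by $1$. If $\varphi_n\le2|T|$, Lemma \ref{lem:4} applies by \eqref{eq:X}, and gives at least $Xe^{-\varphi_n-1}D_K^{-1/2}$ values of $a$. By \eqref{eq:avg} and \eqref{eq:q}, the number of pairs is at least
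\[
\frac{qX}{2eG\Omega_TD_K^{1/2}}>36\,k\,e^\Lambda.
\]

All these $a$ satisfy $|a|_v\le2^{d_v}M_v$. This subset of $K_v$ can be divided into at most $36e^\Lambda$ classes, within each of which $|a-a'|_v\le M_ve^{-\Lambda}$. For finite $v$ we have $M_v=1$, and we take the residue classes modulo the power of $v$ of norm $e^\Lambda$. For real $v$ we take $\lceil4e^\Lambda\rceil$ intervals, and for complex $v$ we take $\lceil4\sqrt2\,e^{\Lambda/2}\rceil^2$ squares. Hence there are $k$ distinct pairs $(n_i,a_i)$ with all $a_i$ in one class.

The $n_i$ are distinct. For if $n_i=n_j$ and $a_i\ne a_j$, the product formula gives
\[
1=\prod_w|a_i-a_j|_w|\xi|_w^{n_i/q}\le2^dXe^{-\Lambda}=2^de^{-E}<1.
\]
After ordering the $n_i$, all hypotheses of Proposition \ref{prop:3} hold. It yields
\[
\Lambda\le(\Lambda-E)+d\,h(\xi)/q+(E-1),
\]
which contradicts \eqref{eq:q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
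For each of the three numbers $\eta=\alpha x$, $\beta y$, $1/(\alpha x)$, let $S_\eta$ be the set of primes $\p\in S$ with $|\eta|_\p<1$. By \eqref{eq:unit}, the three sets are disjoint. We choose $\eta$ in one of two ways, the first of which is Le Fourn's device \cite{LF}. In both cases $T$ denotes the union of the two other sets.
\begin{itemize}
\item Choose $\eta$ so that $S_\eta$ avoids two primes of $S$ of largest norm (all primes, if $t\le2$), and put $P=P'_S$. Here $\Omega_T\le\Omega_S$.
\item Choose $\eta$ so that $\Omega_{S_\eta}$ is maximal, and put $P=P_S$. Here $\Omega_T\le\Omega_S^{2/3}$.
\end{itemize}
The primes in $S_\eta$ have norm at most $P$. It is enough to prove the bound $D_K^{1/2}\Omega_T\Psi(P)H$. We have
\begin{equation}\label{eq:xy}
\max(h(x),h(y))\le h(\eta)+2H,
\end{equation}
so we may assume $h(\eta)\ge2H$.

Put $\xi=1-\eta$, which is $\beta y$, $\alpha x$ or $-\beta y/(\alpha x)$. It is a unit at the primes of $S\setminus T$. Outside $S$ it has the same valuations as $\beta$, $\alpha$ or $\beta/\alpha$. So Theorem \ref{thm:3} applies with $G=4dH$.

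The places outside $S$ contribute at most $dH$ to $d\,h(\eta)=\sum_w\log^+|1/\eta|_w$. Also $h(\xi)\le h(\eta)+\log2<\frac32h(\eta)$. Hence there is a place $v$, either infinite or in $S_\eta$, with
\begin{equation}\label{eq:lam}
\lambda:=-\log|\xi-1|_v\ge\frac{d\,h(\eta)}{2s}>\frac{d\,h(\xi)}{3s}.
\end{equation}

Let $L$ be as in \eqref{eq:L}, so that $L\ge\max(44,s)$, and take $k=\lceil12sL\rceil$. Then $\kappa\le d\log(33sL)\le3d\log L$. From $\log L\le L/(4d)+\log(4d/e)$ we get
\[
2\kappa\le L/2+2d\log(ds)+8d,
\]
and consequently
\[
2\kappa+4t+\log D_K+14+\log P\le L.
\]
So there is a number $\Lambda\le L$ admissible in Theorem \ref{thm:3}. For it, $4\Lambda\,d\,h(\xi)/k\le d\,h(\xi)/(3s)<\lambda$. The second term in the maximum must therefore be the larger one, and \eqref{eq:lam} gives
\[
h(\eta)\le32sL\,D_K^{1/2}\Omega_TH\exp\bigl(\sqrt{\kappa L}+\kappa/2+11\bigr).
\]
Since $32sL+2\le ek\le e^\kappa$, it follows from \eqref{eq:xy} that
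\[
\max(h(x),h(y))\le D_K^{1/2}\Omega_TH\exp\bigl(\sqrt{\kappa L}+\tfrac32\kappa+11\bigr).
\]
Finally $\kappa\le L/2$ and $\sqrt{\kappa L}>17$. The exponent is thus at most $2.8\sqrt{\kappa L}\le5\sqrt{dL\log L}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
We separate large and small exponents as in \cite{P2}. Define $B$ by $\log B=\sqrt{\log R\,\log^*\log R}$. Let $S$ consist of $\infty$ and the primes with $\ord_p(abc)>B$. By \cite[Theorem 16.8]{P1},
\[
\prod_{p\mid abc}\ord_p(abc)\ll R^3,
\]
so $t\ll\log R/\log B$. Hence $\log\Omega_S\le t\log(2\log R)\ll\log B$. Also $L\ll\log R$, so $\log\Psi(P'_S)\ll\log B$. Write $a/c=\alpha x$ and $b/c=\beta y$, with $S$-units $x,y$ and with $\alpha,\beta$ prime to $S$. Then $H\le B\log R$, and Theorem \ref{thm:1} gives $\log c\le h(x)+H\le B^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:4}]
Let $p\nmid ab$. Apply Theorem \ref{thm:3} with $K=\Q$, $\xi=(a/b)^{p-1}$, $v=p$ and $G=1$, taking for $T$ the primes dividing $ab$. Choose $k=\lceil p^{3/10}\rceil$ and $\Lambda=\log p$. Then $\kappa=0.3\log p+O(1)$, so \eqref{eq:Lam} holds for large $p$. As $\sqrt{0.3}+0.15<0.698$, we obtain
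\[
\ord_p(a^{p-1}-b^{p-1})\le4\max\bigl\{p^{7/10}\log a,\ c\,\Omega_T\,p^{0.698}\bigr\}
\]
with an effective absolute constant $c$. For large $p$ the first term is the larger.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo} E. Bombieri, Effective Diophantine approximation on $\mathbb G_m$, Ann. Scuola Norm. Sup. Pisa 20 (1993), 61--89.
\bibitem{Ca} J. W. S. Cassels, An Introduction to the Geometry of Numbers, Springer, 1959.
\bibitem{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, Invent. Math. 116 (1994), 109--138.
\bibitem{Gy} K. Gy\H ory, Bounds for the solutions of $S$-unit equations and decomposable form equations II, arXiv:1901.11289.
\bibitem{GL} K. Gy\H ory and S. Le Fourn, Improved bounds for some $S$-unit equations, Acta Arith. 214 (2024), 311--326.
\bibitem{GY} K. Gy\H ory and K. Yu, Bounds for the solutions of $S$-unit equations and decomposable form equations, Acta Arith. 123 (2006), 9--41.
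\bibitem{Ja} M. Jaswal, The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$, arXiv:2612.21348.
\bibitem{La} R. Lazarsfeld, Positivity in Algebraic Geometry II, Springer, 2004.
\bibitem{LF} S. Le Fourn, Tubular approaches to Baker's method for curves and varieties, arXiv:1812.06306.
\bibitem{P1} H. Pasten, Shimura curves and the $abc$ conjecture, J. Number Theory 254 (2024), 214--335.
\bibitem{P2} H. Pasten, The largest prime factor of $n^2+1$ and improvements on subexponential $ABC$, arXiv:2312.03566.
\bibitem{P3} H. Pasten, A bound related to the $abc$ conjecture, arXiv:2612.02284.
\bibitem{St} C. L. Stewart, On divisors of Lucas and Lehmer numbers, Acta Math. 211 (2013), 291--314.
\bibitem{SY} C. L. Stewart and K. Yu, On the $abc$ conjecture II, Duke Math. J. 108 (2001), 169--181.
\bibitem{Zh} R. Zhang, A subexponential upper bound for $\log c$ in the $abc$ conjecture, preprint, 2026 (cited from \cite{P3}).
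\bibitem{H10} Hilbert's tenth problem over number fields, preprint, arXiv:2612.08971.
\bibitem{Ten} Ten existential witnesses for the integers in the rationals, preprint, arXiv:2612.50279.
\bibitem{IUT} Explicit $abc$ inequalities via inter-universal Teichm\"uller theory, preprint, arXiv:2612.37637.
\end{thebibliography}

\end{document}
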